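\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{quest}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Mod}{Mod}
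\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Finiteness properties of automorphism groups of special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the outer automorphism group of every special group, in the sense of Haglund and Wise, is finitely presented, and in fact of type $F_\infty$. This was known for right-angled Artin groups and for toral relatively hyperbolic groups. In general only finite generation was available, by a recent theorem of Fioravanti on which we build.

The result follows from a structure theorem. Up to finite index and virtually polycyclic pieces, the outer automorphism group of a special group is an iterated extension of integral general linear groups, mapping class groups, and relative automorphism groups of free products.
\end{abstract}

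\maketitle

\section{Introduction.}

We say that a group is \emph{special} if it is the fundamental group of a compact special cube complex \cite{HW08}. We address two questions about an arbitrary special group $G$.

\begin{quest}\label{Q1}
Is $\out G$ finitely presented? Does it have a classifying space with finite skeleta?
\end{quest}

\begin{quest}\label{Q2}
From which groups is $\out G$ assembled?
\end{quest}

For free abelian groups, surface groups and free groups, Question~\ref{Q1} has a classical positive answer \cite{BS73,Har86,Iva87,CV86}. Both questions are also settled for two larger classes. If $G$ is torsion-free hyperbolic, or toral relatively hyperbolic, the theory of Rips and Sela \cite{RS94} describes $\out G$ in terms of Grushko and JSJ decompositions, and $\out G$ virtually has a finite classifying space \cite{Lev05,GL15}. If $G$ is a right-angled Artin group, generators for $\out G$ are due to Servatius and Laurence \cite{Ser89,Lau95} and a finite presentation is due to Day \cite{Day09}. Day and Wade \cite{DW19} then found a subnormal series that virtually yields a finite classifying space.

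Neither approach applies to general special groups. The first needs negative curvature, and the second needs a standard generating set.

The systematic study of automorphisms of special groups was begun by Fioravanti in \cite{Fio24}, where coarse-median preserving automorphisms are realised as homotheties of median spaces. He then related automorphisms to splittings \cite{Fio23}, showed that $\out G$ is virtually torsion-free of finite virtual cohomological dimension \cite[Theorem~C]{Fio25}, and proved in \cite{Fio26} that $\out G$ is finitely generated.

That last paper also identifies generators. Recall that a \emph{Dehn twist} of an amalgam $A*_EB$ is an automorphism that fixes $A$ and conjugates $B$ by an element centralising $E$. A Dehn twist of an HNN extension $A*_E$ fixes $A$ and multiplies the stable letter by an element centralising $E$.

\begin{thm}[Fioravanti \cite{Fio26}]\label{Fio}
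Every special group has a finite-index subgroup $H$ such that the Dehn twists of $H$ generate a finite-index subgroup of $\out H$.
\end{thm}

Examples in \cite{Fio26} show that the passage to $H$ is necessary. As far as we know, finite presentability has remained open both for $\out G$ and for $\out H$. Our main result answers Question~\ref{Q1}.

\begin{thmintro}\label{A}
For every special group $G$, the groups $\out G$ and $\aut G$ are of type $F_\infty$. In particular, they are finitely presented.
\end{thmintro}

Together with \cite[Theorem~C]{Fio25}, this shows that a finite-index subgroup of $\out G$ has a finitely dominated classifying space.

Theorem~\ref{A} is a consequence of the following answer to Question~\ref{Q2}. Given a free product decomposition of a group $X$ with factors $\cF$ and a free part, let $\out(X;\cF)$ be the group of outer automorphisms that act on each factor as a conjugation. This is often called a Fouxe-Rabinovitch group.

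\begin{thmintro}\label{B}
Let $G$ be special. There are normal subgroups $1=\La_0\leq\La_1\leq\dots\leq\La_n$ of $\out G$ with the following properties.
\begin{enumerate}
\item The quotient $\out G/\La_n$ is virtually polycyclic.
\item Modulo a virtually polycyclic normal subgroup, each $\La_t/\La_{t-1}$ is a finite direct product of groups $Q/R$. Here $R$ is virtually polycyclic and $Q$ has finite index in one of:
\begin{itemize}
\item $\GL_r\Z$ for some $r$;
\item a finite product of mapping class groups of compact surfaces;
\item an extension of $\out(X;\cF)$ with kernel $X^k$, where $X$ is virtually special and $k\geq0$.
\end{itemize}
\end{enumerate}
\end{thmintro}

\subsection{On the proof of Theorems~\ref{A} and~\ref{B}.}

No single splitting of $G$ sees all automorphisms, since splittings over different subgroups can cross each other. This happens already in $F_2\times F_2$. We work instead with a family $\cP$ of subgroups that is invariant under commensurations and finite up to conjugacy. Given $C\in\cP$, splittings over subgroups of $C$ \emph{relative to $C$} never cross, so there is a maximal one. From these trees we extract finitely many \emph{components} $a$, each with a subgroup $L_a\leq\out G$ that is normalised by a finite-index subgroup. The proof has three steps.
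\begin{enumerate}
\item The $L_a$ virtually generate a group containing all Dehn twists. Each component has a homomorphism $\rho_a$ that virtually maps $L_a$ onto one of the groups in Theorem~\ref{B}. Its kernel on $L_a$ is virtually polycyclic modulo earlier components.
\item Earlier components have virtually polycyclic image under $\rho_a$. This controls the intersections of the $L_a$, and hence the relations between Dehn twists.
\item The construction is compatible with finite-index subgroups. This lets us apply Theorem~\ref{Fio} to a subgroup and draw conclusions on $G$ itself.
\end{enumerate}

Theorem~\ref{Fio} is used only in the last step, and it is the only result of \cite{Fio26} that we need. The idea of filtering $\out G$ by means of invariant subgroups is modelled on \cite{DW19}. We borrow $G$--parabolic and singular subgroups from \cite{Fio23,Fio25}, and we rely throughout on Guirardel and Levitt's JSJ theory and trees of cylinders \cite{GL11,GL17}.

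\subsection{Further questions.}

Our arguments leave the following open.

\begin{quest}
Does $\out G$ virtually have a \emph{finite} classifying space?
\end{quest}

\begin{quest}
Does Theorem~\ref{A} hold for virtually special groups? Does it hold for the coarse-median preserving subgroups of $\out G$ introduced in \cite{Fio24}?
\end{quest}

{\bf Outline of the paper.} Section~\ref{prelim} collects background material and introduces $\cP$. Section~\ref{local} studies automorphisms that are inner on the vertex groups of a tree. The three steps above occupy Sections~\ref{components}, \ref{independence} and~\ref{descent}, respectively.

\section{Preliminaries.}\label{prelim}

\subsection{Conventions.}

We call a group \emph{negligible} if it is virtually polycyclic. Negligible groups are of type $F_\infty$, and they are closed under subgroups, quotients and extensions. If a subgroup $P$ normalises $\La$, we say that $P$ is \emph{negligible modulo $\La$} when $P\La/\La$ is negligible. Type $F_\infty$ is invariant under commensurability, and it passes to extensions and to quotients by normal subgroups of type $F_\infty$ \cite[Section~7.2]{Geo08}.

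An automorphism of $G$ is \emph{inner on} $P\leq G$ if it agrees on $P$ with conjugation by an element of $G$.

\begin{lem}\label{finite index}
\begin{enumerate}
\item[]
\item Let $G$ be finitely generated and let $G_0\leq G$ have finite index. Let $\Phi\leq\aut G$ consist of automorphisms that are inner on each of $P_1,\dots,P_k$. Then, for all $\varphi$ in a finite-index subgroup of $\Phi$, we have $\varphi(g)g^{-1}\in G_0$ for all $g\in G$, and $\varphi$ agrees on each $P_i$ with conjugation by an element of $G_0$.
\item Let $\mathcal{L}$ be a finite, conjugacy-invariant family of subgroups of a group $\Omega$, and let $\Omega^0\lhd\Omega$ have finite index. Then $\langle L\cap\Omega^0\mid L\in\mathcal L\rangle$ has finite index in $\langle L\mid L\in\mathcal L\rangle$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we can assume that $G_0$ is characteristic. The tuples $(\varphi,g_1,\dots,g_k)$ such that $\varphi|_{P_i}$ is conjugation by $g_i$ form a group, with product $(\varphi,g_i)(\psi,h_i)=(\varphi\psi,\varphi(h_i)g_i)$. Reduction modulo $G_0$ maps it to a finite group, and we take the kernel.

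In (2), the first group is normal, and the quotient is generated by a finite conjugacy-invariant set of torsion elements. It is finite by Dietzmann's lemma \cite[14.5.7]{Rob96}.
\end{proof}

\subsection{Centralisers and parabolics.}

Fix a special group $G$. We view it as a subgroup of a right-angled Artin group $\A=\A_\Gamma$ that acts cocompactly on a convex subcomplex $\mathcal K$ of the universal cover of the Salvetti complex \cite{HW08}. A \emph{parabolic} is a conjugate of some $\A_\Delta$ with $\Delta\subseteq\Gamma$. We write $\Delta^\perp$ for the set of vertices adjacent to all vertices of $\Delta$. The following facts are standard.

\smallskip
(A1) Roots in $\A$ are unique, and two elements either commute or freely generate a free group \cite{Bau81}. Hence, if $x$ commutes with $gxg^{-1}$, then $x=gxg^{-1}$. Virtually solvable subgroups are finitely generated abelian, and commensurable subgroups have the same centraliser.

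\smallskip
(A2) Each subgroup $P\leq\A$ lies in a unique smallest parabolic. After conjugating, this is $\A_\Delta$, and we call $\Delta=\supp P$ the \emph{support} of $P$. Write $\Delta$ as a join of irreducible graphs $\Delta_1,\dots,\Delta_m$. We say that $P$ is \emph{reducible} if $m\geq2$. The projections of $P$ to the $\A_{\Delta_i}$ are its \emph{factors}, and each is cyclic or non-abelian. The normaliser of $P$ lies in $\A_\Delta\times\A_{\Delta^\perp}$. The centraliser of $P$ is the product of $\A_{\Delta^\perp}$ and the maximal cyclic subgroups containing the cyclic factors \cite{Ser89,AM15}.

It follows that $[P,P]$ has no cyclic factors, and that its support is the union of the $\Delta_i$ corresponding to non-abelian factors. So the centraliser of $[P,P]$ is parabolic, it is unchanged on passing to a finite-index subgroup of $P$, and it meets $P$ in the centre of $P$.

\smallskip
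(A3) A \emph{$G$--parabolic} is the intersection of $G$ with a parabolic. These subgroups are special, root-closed in $G$, closed under intersections, and finite in number up to $G$--conjugacy. None of them properly contains a $G$--conjugate of itself. If a $G$--parabolic $P$ lies in a product of parabolics, then the product of its intersections with these parabolics has finite index in $P$. See \cite[Section~2.1]{Fio25}.

\smallskip
Let $C$ be a $G$--parabolic with support $\Delta$. By (A2) and (A3), we have $N_G(C)=G\cap(\A_\Delta\times\A_{\Delta^\perp})$, and $Z_G(C)$ is the kernel of the projection of $N_G(C)$ to the $\A_{\Delta_i}$ corresponding to non-abelian factors of $C$. So both groups are $G$--parabolic, and $C\cdot Z_G(C)$ has finite index in $N_G(C)$. The quotients $N_G(C)/C$ and $N_G(C)/Z_G(C)$ embed in $\A$. The group $N_G(C)$ contains its own centraliser, so it is self-normalising.

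\subsection{Intrinsic subgroups.}

Automorphisms need not preserve $G$--parabolics, so we restrict to a subfamily.

\begin{defn}
A $G$--parabolic $P$ is \emph{intrinsic} if, for every isomorphism $\alpha\colon G_1\to G_2$ between finite-index subgroups of $G$, there is a $G$--parabolic $P'$ with $\alpha(P\cap G_1)=P'\cap G_2$. We denote by $\cP=\cP(G)$ the family of intrinsic subgroups.
\end{defn}

The family $\cP$ is $(\aut G)$--invariant and finite up to conjugacy. By the previous subsection, it is closed under intersections, centralisers and normalisers, and it contains $G$ and $Z_G([K,K])$ for every $K\leq G$. If $H\leq G$ has finite index, then $P\mapsto P\cap H$ is a bijection $\cP(G)\to\cP(H)$.

The \emph{height} of $C\in\cP$ is the maximal length of a chain in $\cP$ with top $C$. The \emph{hull} of $E\leq G$ is the smallest intrinsic subgroup containing $E$. If $C$ is the hull of $E$, then
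\begin{equation}\label{hull}
Z_G(C)\leq Z_G(E)\leq N_G(C)\qquad\text{and}\qquad Z_G(E)/Z_G(C)\text{ is abelian.}
\end{equation}
For the last assertion, note that the centraliser of $[Z_G(E),Z_G(E)]$ is intrinsic and contains $E$, so it contains $C$.

\begin{nota}\label{notation}
Given $C\in\cP$, write $Z=Z_G(C)$ and $N=N_G(C)$. If $Z$ is non-abelian, set $D=[Z,Z]$ and $\Theta=\supp D$. Conjugating in $\A$, we assume that $D\leq\A_\Theta$, so that $N\leq\A_\Theta\times\A_{\Theta^\perp}$. Let $\pi$ be the projection to $\A_\Theta$, and set
\[X=\pi(N),\qquad X_0=G\cap\A_\Theta,\qquad B=N\cap\ker\pi=Z_N(D).\]
The special group $X_0$ lies in $Z$ and has finite index in $X$. The group $X$ is centreless and acts faithfully on $D$. The support of $C$ is disjoint from $\Theta$, we have $C\leq B$, and $B/C$ is central in $N/C$.

We say that $C$ is \emph{closed} if $Z$ is non-abelian and $C=Z_G(D)$. In this case $B=C$.
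\end{nota}

For closed $C$, a \emph{singular subgroup} of $X$ is a subgroup that is maximal among those that are virtually a direct product of two infinite groups.

\begin{lem}\label{singular}
Every reducible subgroup of $X$ lies in a singular one. This applies to the centraliser of a nontrivial element whenever it is not cyclic. Singular subgroups are reducible and finite in number up to conjugacy, and their preimages in $N$ are intrinsic.
\end{lem}
\begin{proof}
By (A2), virtual products of infinite groups are reducible, and so are non-cyclic subgroups with nontrivial centre. Conversely, let $\Sigma\leq X$ be reducible. The intersection of $X$ with the smallest parabolic containing $\Sigma$ has $G$--parabolic preimage in $N$, so it is a virtual product by (A3). Thus singular subgroups are the maximal reducible subgroups, and their preimages are $G$--parabolic. Finiteness follows from (A3) applied to $N$. The preimages are intrinsic because their definition is invariant under commensurations.
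\end{proof}

\subsection{Trees.}

Trees are simplicial, and actions have no inversions and finitely many orbits of edges. A tree $S$ \emph{dominates} $T$ if all elliptic subgroups of $S$ are elliptic in $T$. A finitely generated non-elliptic subgroup $P$ has a minimal subtree $\Min(P)$.

\begin{lem}\label{commuting}
Let $G$ act on a tree and let $P\leq G$ be finitely generated and non-elliptic.
\begin{enumerate}
\item The commutator subgroup of $Z_G(P)$ fixes an edge.
\item Either $P$ acts by translations on a line, or $Z_G(P)$ fixes $\Min(P)$ pointwise.
\item If $P$ is abelian, its elliptic elements form a subgroup with cyclic quotient that fixes a line.
\end{enumerate}
\end{lem}
\begin{proof}
The centraliser of a loxodromic element acts by translations on its axis. This gives (1) and (3). If $P$ does not act by translations on a line, it also shows that each element of $Z_G(P)$ is elliptic. The fixed set of such an element is a $P$--invariant subtree, so it contains $\Min(P)$.
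\end{proof}

We will use the following results.

\smallskip
(T1) \cite[Section~2]{GL17} Let $G$ be finitely presented and let $\cH$ be a finite family of finitely generated subgroups. Consider the trees in which the members of $\cH$ are elliptic and all edge groups belong to a given family, closed under conjugation and subgroups. Among them is a JSJ tree with finitely generated edge and vertex groups, and all JSJ trees have the same elliptic subgroups. If all permitted edge groups are conjugate into members of $\cH$, then a JSJ tree dominates all these trees.

\smallskip
(T2) \cite[Sections~5--6]{GL17} Let $X\leq\A$ be finitely presented and let $\cH$ be as above, with every $\Z^2\leq X$ conjugate into a member of $\cH$. We count the trivial group as cyclic. A subgroup is \emph{universally elliptic} if it is elliptic in all cyclic splittings of $X$ relative to $\cH$. A JSJ tree for these splittings refine one for the free splittings relative to $\cH$, and each of its vertex groups is universally elliptic or \emph{flexible}.

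A flexible group is \emph{quadratically hanging} (QH). That is, it is the fundamental group of a compact hyperbolic surface, and incident edge groups and conjugates of members of $\cH$ meet it in subgroups of boundary subgroups. Its universally elliptic subgroups are precisely the subgroups of boundary subgroups. The essential simple closed geodesics $\delta$ fill the surface, and each is dual to a cyclic splitting $T_\delta$ of $X$ relative to $\cH$.

If $X$ is one-ended relative to $\cH$, any QH vertex group of a cyclic splitting relative to $\cH$ is conjugate into a flexible group, provided that its surface contains an essential simple closed geodesic.

\smallskip
(T3) \cite{GL11} An admissible equivalence relation on edge groups partitions the edges of a minimal tree $T$ into subtrees, the \emph{cylinders}. The \emph{tree of cylinders} is the incidence graph between the cylinders and the vertices lying in at least two of them. It is minimal, it is dominated by $T$, and it depends only on the elliptic subgroups of $T$.

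\smallskip
(T4) \cite[Section~IV.1]{DD89} Let $X_1$ be a finite-index normal subgroup of a torsion-free group $X$. Let $X_1$ act on a tree with trivial edge groups, and suppose that its family of elliptic subgroups is $X$--invariant. Then $X$ acts on a tree with trivial edge groups in which $X_1$ has the same elliptic subgroups.

\section{Locally inner automorphisms.}\label{local}

For a $G$--tree $T$, let $\Loc(T)\leq\out G$ consist of the classes of automorphisms that are inner on every vertex group. Every Dehn twist lies in $\Loc(T)$ for a tree $T$ with one orbit of edges.

\subsection{Twisting data.}

A \emph{twisting datum} $r$ assigns an element $r_e\in Z_G(G_e)$ to each oriented edge $e$ of $T$, so that $r_{\bar e}=r_e^{-1}$ and $r_{ge}=gr_eg^{-1}$. Write $r(v,w)$ for the product of the $r_e$ along the geodesic from $v$ to $w$. For each vertex $x$, the formula
\begin{equation}\label{formula}
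\varphi_{r,x}(g)=r(x,gx)\cdot g
\end{equation}
defines an endomorphism of $G$ that agrees on $G_v$ with conjugation by $r(x,v)$. Changing $x$ changes it by an inner automorphism.

Define the product of two data by
\[(r*s)_e=\varphi_{r,v}(s_e)\cdot r_e,\qquad\text{where $v$ is the initial vertex of $e$.}\]
Induction on distance gives $(r*s)(x,v)=\varphi_{r,x}(s(x,v))\cdot r(x,v)$, and hence $\varphi_{r*s,x}=\varphi_{r,x}\circ\varphi_{s,x}$. So twisting data form a monoid, in which $r$ is invertible exactly when $\varphi_{r,x}$ is an automorphism. Let $\Tw(T)$ be the group of invertible data.

The natural homomorphism $\Tw(T)\to\Loc(T)$ is onto. Indeed, if $\varphi$ is inner on all vertex groups, we can choose a function $\gamma$ from vertices to $G$ with $\gamma(gv)=\varphi(g)\gamma(v)g^{-1}$, and set $r_e=\gamma(v)^{-1}\gamma(w)$ for each edge $e=vw$. As in Lemma~\ref{finite index}(1), the data with values in a given finite-index subgroup of $G$ contain a finite-index subgroup of $\Tw(T)$.

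These definitions make sense for any group acting on a tree. If $T'$ is a collapse of $T$, we identify $\Tw(T')$ with the subgroup of data that are trivial on the collapsed edges. Next, let $Y\subseteq T$ be a subtree with stabiliser $N$ whose distinct translates share no edges. Then $\Tw(Y)$, defined for the action of $N$, embeds in $\Tw(T)$: we extend each datum equivariantly to the translates of $Y$, and trivially elsewhere.

\begin{lem}\label{abelian edge}
Consider a subgroup $\Omega\leq\Tw(T)$, an edge $e$ with initial vertex $v$, and an abelian subgroup $A\leq Z_G(G_e)$. Suppose that $r_e\in A$ and $\varphi_{r,v}(A)=A$ for all $r\in\Omega$. Then there is a homomorphism from $\Omega$ to a negligible group, on whose kernel $r_e=1$. In particular, this applies to $\Omega=\Tw(T)$ when $Z_G(G_e)$ is abelian.
\end{lem}
\begin{proof}
Send $r$ to the affine map $z\mapsto\varphi_{r,v}(z)r_e$ of $A$. This is a homomorphism. If $z\in A$ is elliptic, then $\varphi_{r,v}(z)$ is conjugate to $z$ and commutes with it, so it equals $z$ by (A1). Thus all linear parts fix pointwise a subgroup with cyclic quotient, and they form a virtually abelian group.
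\end{proof}

\subsection{Admissible trees.}

A $G$--tree is \emph{admissible} if the hull of each edge group is elliptic. For $C\in\cP$, a \emph{$C$--edge} is an edge whose stabiliser has hull $C$. A \emph{$C$--tree} is a tree in which $C$ is elliptic and all edge groups are conjugate into $C$. Such trees are admissible.

By (T1), there is a $C$--tree $S_C$ that dominates all $C$--trees. Every automorphism preserving the conjugacy class of $C$ preserves the family of elliptic subgroups of $S_C$. Since $S_C$ cannot be properly refined, each of its vertex groups $V$ has the following property:
\begin{equation}\label{rigid}
\text{$V$ does not split over a subgroup of a conjugate of $C$, relative to all $V\cap gCg^{-1}$.}
\end{equation}

\begin{lem}\label{retraction}
Let $T$ be admissible and let $C$ have maximal height among the hulls of its edge groups. Let $Y$ be the union of the $C$--edges. Let $T'$ be obtained by collapsing the translates of $Y$, and $T''$ by collapsing all other edges.
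\begin{enumerate}
\item The set $Y$ is a subtree with stabiliser $N=N_G(C)$, and it contains the fixed set of $C$.
\item We have $\Tw(T)=\Tw(T')\rtimes\Tw(T'')$ and $\Tw(T'')=\Tw(Y)$.
\item The group $\Tw(T)$ is an iterated semidirect product of groups, each of which maps into $\Loc(S_{C'})$ for some hull $C'$ of an edge group of $T$.
\end{enumerate}
\end{lem}
\begin{proof}
By maximality, an edge fixed by the stabiliser of a $C$--edge is again a $C$--edge. Since $C$ is elliptic, this gives (1). By \eqref{hull}, all data take values in $N$ on $Y$, so $\Tw(T'')=\Tw(Y)$.

For $e\subseteq Y$, we have $s_e\in N$, so \eqref{formula} shows that $(r*s)_e$ only depends on the restrictions of $r$ and $s$ to $Y$. Restriction to $Y$ is therefore a retraction of $\Tw(T)$ onto $\Tw(Y)$ with kernel $\Tw(T')$. This proves (2). Finally, $T''$ is a $C$--tree and $T'$ is admissible with fewer orbits of edges, so (3) follows by induction.
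\end{proof}

\subsection{Shadows.}

Let $N\in\cP$ contain its centraliser, so that $N$ is self-normalising. A \emph{shadow} of $N$ is a subgroup of some $N\cap V$, where $V\not\leq N$ is elliptic in $S_N$. Taking $V$ to be a conjugate of $N$, we obtain:
\begin{equation}\label{shadow}
\text{a subgroup of $N$ that is centralised by an element outside $N$ is a shadow.}
\end{equation}

If $N$ is not a shadow of itself, it is the stabiliser of a vertex $x\in S_N$. We then collapse the orbits of the edges at $x$ whose other endpoint has stabiliser inside $N$, which does not change elliptic subgroups. Afterwards, the shadows are exactly the subgroups of the edge groups at $x$. In all cases, they are the subgroups of finitely many conjugacy classes of finitely generated subgroups of $N$.

An outer automorphism is \emph{supported on $N$} if it has a representative $\varphi$ such that:
\begin{itemize}
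\item $\varphi(N)=N$, and $\varphi$ agrees on each shadow with conjugation by an element of $N$;
\item $\varphi$ is inner on each elliptic subgroup of $S_N$ that is not conjugate into $N$.
\end{itemize}
Every automorphism of $N$ that is inner on all shadows extends, across the graph of groups $S_N/G$, to an outer automorphism supported on $N$. The extension is unique modulo $\Loc(S_N)$.

\begin{lem}\label{transverse}
Let $T$ be a $G$--tree with an $N$--invariant subtree $Y$ such that each edge of $T$ lies in $gY$ for exactly one coset $gN$. Then the shadows of $N$ are elliptic in $Y$, and all elements of $\Tw(Y)$ define outer automorphisms supported on $N$.
\end{lem}
\begin{proof}
The incidence graph between the vertices of $T$ and the cosets $gN$ is an $N$--tree, so it is dominated by $S_N$. Hence shadows fix vertices of $Y$, and the elliptic subgroups of $S_N$ that are not conjugate into $N$ fix vertices of $T$. Now use \eqref{formula} with $x\in Y$.
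\end{proof}

\section{Components.}\label{components}

Let $C\in\cP$ be closed, and use Notation~\ref{notation}. Let $\cH$ consist of the singular subgroups of $X$ and the images of the shadows of $N$. Let $J$ be a JSJ tree as in (T2). We also view $J$ as a tree on which $N$ acts. Its flexible vertex groups in $X$ are the \emph{surfaces} of $C$.

\begin{defn}
A \emph{component} $a$ of $G$ is a conjugacy class of intrinsic subgroups together with one of the following three types. Each component has a subgroup $\wt L_a\leq\out G$.
\begin{enumerate}
\item[(F)] \emph{Free type:} any $C\in\cP$. We set $\wt L_a=\Loc(S_C)$.
\item[(S)] \emph{Surface type:} a closed $C\in\cP$. Here $\wt L_a$ consists of the classes supported on $N$ whose restriction to $N$ is inner, in $N$, on every subgroup with universally elliptic image in $X$.
\item[(L)] \emph{Linear type:} a subgroup $N\in\cP$ containing $W:=Z_G(N)$. Here $\wt L_a$ consists of the classes supported on $N$ whose restriction to $N$ has a representative acting trivially on $N/W$.
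\end{enumerate}
\end{defn}

There are finitely many components, and conjugation in $\out G$ permutes the groups $\wt L_a$. We sort the components into \emph{tiers} $1,\dots,n$. First come those of free type, with one tier for each height of $C$, in increasing order. Next come those of surface type, sorted in the same way. All components of linear type form the last tier.

Let $\out^0G\lhd\out G$ be the finite-index subgroup that preserves the conjugacy class of each intrinsic subgroup, of each surface, and of each marker (see Subsection~\ref{free}). Set
\[L_a=\wt L_a\cap\out^0G\ \lhd\ \out^0G.\]
Let $\La_t$ and $\wt\La_t$ be generated, respectively, by the $L_a$ and by the $\wt L_a$ in tiers $\leq t$. Both are normal in $\out G$. By Lemma~\ref{finite index}(2), $\La_t$ has finite index in $\wt\La_t$. By Lemma~\ref{retraction}(3), if $T$ is admissible, then $\Loc(T)$ lies in the group generated by the free-type $\wt L_a$ corresponding to the hulls of its edge groups.

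\subsection{Dehn twists.}

\begin{prop}\label{twists}
Every Dehn twist of $G$ lies in some $\wt L_a$.
\end{prop}
\begin{proof}
Let the twist $\tau$ be given by a datum $r$ on a tree $T$ with one orbit of edges. Fix an edge $e$, set $E=G_e$ and $z=r_e$, and let $P$ be the hull of $E$. If $P$ is elliptic, then $T$ is a $P$--tree and $\tau\in\Loc(S_P)$.

Suppose that $P$ is not elliptic. Let $\Delta_1,\dots,\Delta_m$ be the join factors of $\supp P$. The groups $P_i=P\cap\A_{\Delta_i}$ commute, are normal in $N_G(P)$, and virtually generate $P$. So we can assume that $P_1$ is not elliptic.

\smallskip
{\bf Case~1:} \emph{$P_1$ acts by translations on a line $\ell$.}

The group $N=N_G(P)$ preserves $\ell$. Let $ge$ be an edge of $\ell$. A subgroup of index at most $2$ in $E$ fixes $\ell$, so it lies in $gPg^{-1}$. Since $gPg^{-1}$ is root-closed and intrinsic, it contains $E$, and hence $P$. Thus $g\in N$. It follows that the edges of $\ell$ form the orbit $N\cdot e$, and $\tau$ is supported on $N$ by Lemma~\ref{transverse}.

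The group $E$ contains the commutator subgroup of a finite-index subgroup of $N$. By \eqref{hull} and (A2), $z$ is central in $N$. Now \eqref{formula} shows that $\tau$ lies in the linear-type group of $N$.

\smallskip
{\bf Case~2:} \emph{$P_1$ does not act by translations on a line.}

Then $P_1$ is non-abelian, and $C:=Z_G(P_1)=Z_G([P_1,P_1])$ is intrinsic and closed. We use Notation~\ref{notation} for $C$, and note that $E\leq P\leq N$ and $P_1\leq X_0$.

By Lemma~\ref{commuting}(2), $C$ fixes an edge. If $C$ fixes $ge$, then $C\leq gPg^{-1}$. Since $\supp C$ is disjoint from $\Delta_1$, the group $C$ commutes with $gP_1g^{-1}$. So $C\leq gCg^{-1}$ and $g\in N$. Hence the edges fixed by $C$ form the orbit $N\cdot e$. By Lemma~\ref{transverse}, $\tau$ is supported on $N$ and the shadows of $N$ are elliptic in $T$. Moreover, $z\in Z$, because $C\leq E$.

If $\pi(z)=1$, then $z\in Z\cap C$ is central in $N$, and $\tau$ lies in the linear-type group of $N$.

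If $\pi(z)\neq1$, we claim that $Z_X(\pi(z))$ is cyclic. Otherwise it lies in a singular subgroup $\Sigma$. The preimage of $\Sigma$ is intrinsic and contains $E$, so $P_1\leq\Sigma$. Since $\Sigma$ is reducible and $P_1$ is not, some nontrivial element of $\Sigma$ commutes with $P_1$. This contradicts the equality $C=Z_G(P_1)$.

Thus $\pi(E)$ is cyclic, and its nontrivial elements have cyclic centraliser in $X$. By Lemma~\ref{commuting}(3), no $\Z^2\leq X$ contains a loxodromic, so singular subgroups are elliptic. The fixed tree of $C$ is therefore a cyclic splitting of $X$ relative to $\cH$, and $\tau$ lies in the surface-type group of $C$.
\end{proof}

The rest of this section is devoted to the following result.

\begin{prop}\label{layers}
For every component $a$, in tier $t$, there are a homomorphism $\rho_a$ defined on $\out^0G$ and a subgroup $Q_a$ of its target with the following properties.
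\begin{enumerate}
\item The group $Q_a$ is trivial or is one of the groups listed in Theorem~\ref{B}. It is of type $F_\infty$, it is normalised by the image of $\rho_a$, and it contains $\rho_a(L_a)$ with finite index.
\item The group $L_a\cap\ker\rho_a$ is negligible modulo $\La_{t-1}$.
\end{enumerate}
\end{prop}

In part~(2), we can equivalently work modulo $\wt\La_{t-1}$. For each type, we will call certain components \emph{active}. For the others, $\rho_a$ and $Q_a$ are trivial.

\subsection{Free type.}\label{free}

Let $Y\subseteq S_C$ be the union of the $C$--edges, and let $S'$ be obtained by collapsing the translates of $Y$. The hulls of the edge groups of $S'$ have smaller height than $C$, so $\Loc(S')\leq\wt\La_{t-1}$.

The component is \emph{active} if $Y\neq\emptyset$ and $Z$ is non-abelian. If $Z$ is abelian, then $Z_G(G_e)$ is abelian for each $C$--edge $e$, by \eqref{hull} and (A1). So Lemma~\ref{abelian edge} proves Proposition~\ref{layers} for inactive components. Assume now that $a$ is active.

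The group $N/C$ acts on the tree $Y/C$ with trivial edge groups. If $B\neq C$, then $N/C$ is non-abelian with nontrivial centre, so it is elliptic. In that case $N$ fixes a vertex of $Y$, and all other vertex stabilisers $N_y$ lie in $C$. In every case $B$ is elliptic, $X$ acts with trivial edge groups on the tree $\ov Y=Y/B$, and $\pi(N_y)=1$ implies $N_y\leq C$.

A vertex $y\in Y$ with $N_y\leq C$ is \emph{blank} if $G_y\leq C$, and it is a \emph{marker} otherwise. The stabiliser of a marker fixes no edge, since it would otherwise lie in a conjugate of $C$ containing $C$. So markers correspond bijectively to the maximal elliptic subgroups $V$ of $S_C$ such that $V\not\leq C$ and $V\cap N$ has hull $C$. Indeed, such a group $V\cap N$ fixes only vertices of $Y$. Consequently, automorphisms preserving $C$ permute the markers.

Let $\cM\subseteq\ov Y$ be the image of the set of markers. It is a free $X$--set with finitely many orbits, say $k$. Let $\cF$ be the family of nontrivial vertex groups of $\ov Y$.

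Consider the group of pairs $(\psi,\sigma)$, where $\psi\in\aut X$ and $\sigma$ is a $\psi$--equivariant permutation of $\cM$ preserving each orbit, modulo the pairs defined by elements of $X$. Choosing representatives that preserve $C$, we obtain a homomorphism $\rho_a$ from $\out^0G$ to this group. Let $Q_a$ consist of the classes for which $\psi$ is inner on all members of $\cF$. It is normalised by the image of $\rho_a$, and we have an exact sequence
\[1\to X^k\to Q_a\to\out(X;\cF)\to1.\]

The group $\out(X;\cF)$ acts cocompactly on the contractible spine of the outer space of the free product. Cell stabilisers are virtually products of groups $F^m/Z_F(F)$ with $F\in\cF$ \cite{GL07a,GL07b}. Each $F$ is a retract of $X$ with finitely generated centre, so these stabilisers are of type $F_\infty$. By Brown's criterion \cite{Bro87}, $\out(X;\cF)$ is of type $F_\infty$, and so is $Q_a$.

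\begin{proof}[Proof of Proposition~\ref{layers} for free type]
Recall that $\Tw(S_C)=\Tw(S')\rtimes\Tw(Y)$. On this group, the action on $X$ and $\cM$ is the composition
\[\Tw(S_C)\longrightarrow\Tw(Y)\longrightarrow\Tw(\ov Y)\longrightarrow Q_a.\]
The maps are restriction to $Y$, projection under $\pi$, and $r\mapsto(\varphi_{r,x},\ y\mapsto r(x,y)y)$. The last map is onto. Its kernel is the product of the centralisers $Z_X(X_v)$, where $v$ runs through representatives of the orbits of vertices outside $\cM$.

An element of $\Tw(\ov Y)$ with values in $X_0\leq Z$ is also a datum on $Y$. It is invertible there, since it defines an endomorphism of $N$ that is inner on $B$ and induces an automorphism of $X$. So the second map has finite-index image, which proves~(1).

We turn to (2). The factor $\Tw(S')$ maps into $\wt\La_{t-1}$, so we only need to consider the kernel of $\Tw(Y)\to Q_a$. The kernel of $\Tw(Y)\to\Tw(\ov Y)$ consists of the data with $r_e\in Z_G(G_e)\cap B$ for all $e$. By \eqref{hull}, the commutator subgroup of $Z_G(G_e)\cap B$ lies in $Z\cap B$, which is the centre of $Z$. So $Z_G(G_e)\cap B$ is abelian, and this kernel is negligible by Lemma~\ref{abelian edge}.

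It remains to deal with the factors $Z_X(X_v)$. If $X_v\neq1$, this is the centre of $X_v$, which is negligible. Otherwise, $v$ is the image of a blank vertex $y$, and the factor is $X$.

Given $z\in X_0$, define $\gamma(gy)=gzg^{-1}$, and $\gamma=1$ on the other vertices of $S_C$. This makes sense because $G_y\leq C$. The datum $r_{uw}=\gamma(u)^{-1}\gamma(w)$ defines an inner automorphism. So its restriction to $Y$, which differs from $r$ by an element of $\Tw(S')$, maps into $\Loc(S')$. Since $G_y$ has hull $C$, the orbit $G\cdot y$ meets $Y$ in $N\cdot y$. Hence this restriction projects to the element $z$ of the factor $Z_X(X_v)$. Thus a finite-index subgroup of each blank factor is accounted for by $\wt\La_{t-1}$.
\end{proof}

\subsection{Surface type.}\label{surface}

The component is \emph{active} if $C$ has a surface. For a surface $S$, let $\Mod(S)\leq\out S$ be the subgroup preserving the family of boundary subgroups. It is the mapping class group of a compact surface, and it is of type $F_\infty$ \cite{Har86,Iva87}. Let $Q_a$ be the product of the groups $\Mod(S)$ over the conjugacy classes of surfaces of $C$. By (T2), restriction defines a homomorphism $\rho_a\colon\out^0G\to Q_a$.

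We assume that $N$ is not a shadow of itself, as otherwise $a$ is inactive and $\wt L_a=\Loc(S_N)$. Since shadows are elliptic in $J$, we can refine $S_N$ at $N$ by $J$, obtaining a $G$--tree $\wh J$.

\begin{proof}[Proof of Proposition~\ref{layers} for surface type]
Fix a surface $S$, and let $\wh S\leq N$ be its preimage. This is the stabiliser of a vertex $\sigma\in\wh J$. We refine $\wh J$ further. For each boundary subgroup of $S$, create a new vertex stabilised by its preimage, and join it to $\sigma$ by an edge. Move to this vertex all edges at $\sigma$ whose image in $S$ is a nontrivial subgroup of this boundary subgroup. Then collapse all edges that are not incident to a translate of $\sigma$. The resulting tree $T_S$ satisfies:
\begin{equation}\label{malnormal}
\text{an element fixing two distinct edges at $\sigma$ lies in $C$.}
\end{equation}

By Lemma~\ref{finite index}(1), each element of a finite-index subgroup of $\Mod(S)$ has a representative $\psi$ with the following properties. We have $\psi(s)s^{-1}\in X_0$ for all $s\in S$, and $\psi$ agrees on each boundary subgroup with conjugation by an element of $S\cap X_0$. Then $\psi\times\mathrm{id}$ is an automorphism of $\wh S\leq\A_\Theta\times\A_{\Theta^\perp}$ that fixes $C$ pointwise and is inner on all incident edge groups.

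Extend these automorphisms across the refined graph of groups. We obtain a subgroup $M_S\leq\wt L_a$ that is inner on $C$ and on all vertex groups of $T_S$ outside the orbit of $\sigma$. It virtually surjects onto $\Mod(S)$ and acts trivially on the other surfaces of $C$. This proves~(1).

For (2), consider the restrictions to $N$ of the elements of $L_a\cap\ker\rho_a$. On each $\wh S$, they induce inner automorphisms of $S$, and they act on $C$ as conjugations by elements of $N$. The group $CZ$ has finite index in $N$, and the automorphisms of $\wh S$ that are trivial on both $C$ and $S$ form the negligible group $\Hom(S,C\cap Z)$. So, after passing to a normal subgroup with negligible quotient, the restrictions are inner on each $\wh S$. They are then inner on all vertex groups of $J$, and they come from twisting data for the action of $N$ on $J$.

By Lemma~\ref{abelian edge}, after passing to another normal subgroup with negligible quotient, these data are trivial on the edges $e$ with $Z_N(N_e)$ abelian. Consider one of the other edges. The image of $Z_N(N_e)$ in $X$ is non-abelian, so $\pi(N_e)$ is trivial or lies in a singular subgroup. By Lemma~\ref{singular}, the hull of $N_e$ is elliptic in $J$. Our data therefore extend to data on an admissible collapse of $\wh J$. These define elements of $\wt\La_{t-1}$ that are supported on $N$ and have the given restrictions. Since extensions are unique modulo $\Loc(S_N)\leq\wt\La_{t-1}$, this proves~(2).
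\end{proof}

\subsection{Linear type.}

Let $U$ be the group of homomorphisms $N\to\Z$ that vanish on all shadows. Let $W_0\leq W$ be the subgroup on which all elements of $U$ vanish. The \emph{rank} of the component is the rank of $W/W_0$, and the component is \emph{active} if this is at least $2$. In that case, set $Q_a=\GL(W/W_0)$, which is of type $F_\infty$ \cite{BS73}. Let $\rho_a$ be the action on $W/W_0$ of the representatives that preserve $N$.

\begin{proof}[Proof of Proposition~\ref{layers} for linear type]
By (A1), an automorphism of $N$ that is trivial on $N/W$ and inner on a shadow fixes this shadow pointwise. So $\wt L_a/\Loc(S_N)$ is a quotient of the group of automorphisms of $N$ of the form $g\mapsto g\lambda(g)$ with $\lambda\in U\otimes W$. Such a map is an automorphism exactly when it is invertible on $W/W_0$.

The restrictions of the elements of $U$ form a finite-index subgroup of $\Hom(W/W_0,\Z)$. Hence the image in $\GL(W/W_0)$ contains a principal congruence subgroup. The kernel acts trivially on $W_0$, $W/W_0$ and $N/W$, so it is negligible.
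\end{proof}

\section{Independence of the components.}\label{independence}

\begin{prop}\label{independent}
Let $a\neq b$ be components in tiers $t$ and $s$ respectively, with $s\leq t$. Then $\rho_a(L_b)$ is negligible modulo $\rho_a(\La_{s-1})$.
\end{prop}

We can assume that $a$ is active. By Proposition~\ref{layers}(2), we can also assume that $b$ is active. We use Notation~\ref{notation} for $a$, and we add primes for the objects associated with $b$.

Suppose that $b$ has free type. Let $T$ be obtained from $S_{C'}$ by collapsing all edges other than the translates of the $C'$--edges. Let $\Tw^*(T)$ consist of the invertible data whose values on $C'$--edges lie in $Z'$.

\begin{lem}\label{star}
The subgroup $\Tw^*(T)\leq\Tw(T)$ is normal, with negligible quotient.
\end{lem}
\begin{proof}
Let $e$ be a $C'$--edge with initial vertex $v$. The automorphism $\varphi_{r,v}$ agrees on $C'$ with conjugation by an element of $N'$, so it induces an inner automorphism of $N'/Z'$. It preserves the abelian subgroup $Z_G(G_e)/Z'$. Since $N'/Z'$ embeds in $\A$, it fixes this subgroup pointwise, by (A1). Hence $r\mapsto r_eZ'$ is a homomorphism to $Z_G(G_e)/Z'$.
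\end{proof}

By Lemmas~\ref{retraction} and~\ref{star}, for $b$ of free type it suffices to show that $\rho_a$ takes finitely many values on the elements of $\out^0G$ defined by $\Tw^*(T)$.

\subsection{The case when $a$ has free type.}

Here $b$ also has free type, and no conjugate of $C'$ contains $C$. So no subgroup with hull $C$ fixes an edge of $T$. Let $r\in\Tw^*(T)$ define an element of $\out^0G$.

\smallskip
{\bf Case~1:} \emph{$C$ is elliptic in $T$.}

Then $C$ fixes a unique vertex $x$, and $N\leq G_x$. The automorphism $\varphi=\varphi_{r,x}$ is the identity on $G_x$. We show that it fixes each marker. Let $V$ be the stabiliser of a marker.

We claim that $V\cap G_x\not\leq C$. Suppose otherwise. Since $x$ is the only vertex fixed by $V\cap N$, and $V\not\leq C$, the group $V$ is not elliptic and $x\in\Min(V)$. Any edge of $\Min(V)$ at $x$ gives a splitting of $V$ over a subgroup of $C$. All conjugates of $C$ are elliptic in $T$, so this contradicts \eqref{rigid}.

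Thus $\varphi(V)\cap V\not\leq C$. Stabilisers of distinct vertices of $Y$ intersect in a subgroup of $C$, so $\varphi(V)=V$. Hence $\rho_a(\varphi)=1$.

\smallskip
{\bf Case~2:} \emph{$C$ is not elliptic in $T$.}

By Lemma~\ref{commuting}(1), $D$ fixes an edge of $T$. Let $x$ be an endpoint of it. A conjugate of $Z'$ centralises $D$, so $\supp Z'$ is disjoint from $\Theta$.

Let $\|g\|$ be the number of letters from $\Theta$ in a reduced word for $g\in\A$. This function is subadditive, and it is bounded on each conjugate of $Z'$. By \eqref{formula}, for each fixed $g\in G$, the quantity $\|\varphi_{r,x}(g)\|$ is bounded independently of $r$.

Choose $h\in G$ so that $\varphi:=h\varphi_{r,x}(\cdot)h^{-1}$ preserves $C$. Since $\varphi_{r,x}$ is the identity on $D$, the element $h$ normalises $D$, and so it lies in $\A_\Theta\times\A_{\Theta^\perp}$. By (A3), after multiplying $h$ by an element of $X_0$, we can assume that $\pi(h)$ lies in a fixed finite set. Then $\varphi$ acts on $X$ as conjugation by $\pi(h)$, and $\|\varphi(g)\|$ is still bounded for each fixed $g$.

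It remains to show that each element of $\cM$ has only finitely many images under these automorphisms $\varphi$. Fix a vertex $o\in\mathcal K$ and an equivariant map $f$ from the $1$--skeleton of $\mathcal K$ to $S_C$, sending edges to edge paths, with $f(o)\in Y$. Let $e_1,\dots,e_m$ represent the $N$--orbits of edges of $Y$. By cocompactness, each $f^{-1}(\mathrm{int}\,e_i)$ lies in a bounded neighbourhood of $G_{e_i}\cdot o\subseteq C\cdot o$.

Let $y$ be a marker and pick $g\in G_y\setminus C$. Suppose that $\varphi$ takes $y$ to $y'\neq f(o)$, and let $ne_i$ be the last edge of the geodesic from $f(o)$ to $y'$. The element $\varphi(g)$ fixes $y'$ but not this edge. So $ne_i$ separates $f(o)$ from $\varphi(g)f(o)$, and a geodesic of $\mathcal K$ from $o$ to $\varphi(g)o$ passes uniformly close to $nC\cdot o$.

Geodesics of $\mathcal K$ spell reduced words, and every element of $nC$ has $\|\cdot\|$ equal to the word length of $\pi(n)$. So this word length is at most $\|\varphi(g)\|$ plus a constant. Hence the image of $y'$ in $\cM$ lies in a finite set, as required.\qed

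\subsection{The case when $a$ has surface type.}

Note that an automorphism that is inner on $D$ lies in $\ker\rho_a$, because $C=Z_G(D)$ and $X$ acts faithfully on $D$. Also, if $D$ is not elliptic in a tree, then $C$ fixes $\Min(Z)$ pointwise, by Lemma~\ref{commuting}(2).

\smallskip
{\bf Case~1:} \emph{$b$ has free type.}

Suppose first that $C'=C$. The $C$--edges of $T$ give a free splitting of $X$. It is relative to the singular subgroups, which have no free splittings, and to the shadows, by Lemma~\ref{transverse}. So all surfaces are elliptic in it, and $\Tw(T)$ acts trivially on them.

Suppose now that $C'$ is not conjugate to $C$. We can assume that $D$ is not elliptic in $T$. Let $e$ be an edge of $\Min(Z)$ and let $C_e$ be the hull of its stabiliser, which properly contains $C$. Set $Z_e=Z_G(C_e)\leq Z$.

We claim that $\pi(Z_e)$ lies in a member of $\cH$. If $C_e\not\leq N$, then $Z_e$ is a shadow, by \eqref{shadow}. Otherwise, $\pi(Z_e)$ commutes with the nontrivial group $\pi(C_e)$. It is non-abelian, since $Z_e$ is non-abelian and $Z\cap C$ is abelian. So it lies in a singular subgroup.

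Pick $x\in\Min(Z)$ and $g\in N$. By \eqref{formula}, there are members $H_1,\dots,H_m$ of $\cH$ such that
\[\pi(\varphi_{r,x}(g))\in H_1\cdots H_m\,\pi(g)\qquad\text{for all }r\in\Tw^*(T).\]
Let $S$ be a surface and let $\delta$ be an essential simple closed geodesic on it. Each $H_i$ is elliptic in $T_\delta$, so the translation length of $\pi(\varphi_{r,x}(g))$ in $T_\delta$ is bounded independently of $r$. For elements of $S$, this translation length is proportional to the intersection number with $\delta$. Finitely many such $\delta$ fill the surface, so we obtain only finitely many elements of $\Mod(S)$.

\smallskip
{\bf Case~2:} \emph{$b$ has surface type.}

No conjugate of $C'$ contains $C$. By Subsection~\ref{surface}, the group $L_b$ is virtually generated by $L_b\cap\ker\rho_b$ and the groups $M_{S'}\cap\out^0G$, for the surfaces $S'$ of $C'$. By Proposition~\ref{layers}(2), it suffices to show that $M_{S'}$ is inner on $D$.

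If $D$ were not elliptic in $T_{S'}$, then $C$ would fix a line. By \eqref{malnormal}, it would lie in a conjugate of $C'$. So $D$ is elliptic. We are done if it fixes a vertex outside the orbit of $\sigma'$. Otherwise, after conjugating, $D$ either fixes an edge, and we are again done, or it fixes only $\sigma'$.

In the last case, $C$ also fixes $\sigma'$. Since $X$ contains a surface, it is not singular, so $D$ has irreducible support. Thus $D$ lies in $\A_{\Theta'}$ or in $C'$. If $D\leq C'$, then $M_{S'}$ is inner on it. If $D\leq\A_{\Theta'}$, then $D$ is a non-abelian subgroup of the surface group $S'$. Its centraliser $C$ then has trivial image in $S'$, so $C\leq C'$, which is excluded.\qed

\subsection{The case when $a$ has linear type.}

Represent the elements of $L_b$ by automorphisms preserving $N$. By (A1), if they are inner on a subgroup of $W$, then they fix it pointwise. So it suffices to find a subgroup of $W$ with cyclic quotient on which $L_b$ is inner, or to show that $L_b$ acts trivially on $W/W_0$.

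If $b$ has free type, we take the elements of $W$ that are elliptic in $S_{C'}$. Otherwise $L_b$ is supported on $N'$. If $W$ is not conjugate into $N'$, we take the elements of $W$ that are elliptic in $S_{N'}$. These fix an edge or a vertex whose stabiliser is not conjugate into $N'$, so $L_b$ is inner on them. Assume now that $W\leq N'$.

Suppose that $b$ has surface type. If the image of $W$ in $X'$ is cyclic, we take $W\cap C'$. Otherwise this image lies in a singular subgroup, and $L_b$ is inner on $W$.

Suppose that $b$ has linear type. If $N\not\leq N'$, then $W$ is a shadow of $N'$ by \eqref{shadow}, and $L_b$ is inner on it. If $N\lneq N'$, then $W'\leq W$ is a shadow of $N$, so $W'\leq W_0$. Since $L_b$ acts trivially on $N'/W'$, it acts trivially on $W/W_0$. This completes the proof of Proposition~\ref{independent}.\qed

\subsection{The quotients $\La_t/\La_{t-1}$.}

For $a$ in tier $t$, let $R_a$ be the image under $\rho_a$ of the product of $\La_{t-1}$ and all the $L_b$ with $b\neq a$ in tier $t$. It is normal in the image of $\rho_a$. It is negligible, by Proposition~\ref{independent} and induction on tiers.

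\begin{cor}\label{quotients}
The homomorphism
\[\ov\rho\colon\La_t/\La_{t-1}\longrightarrow\prod_{a\text{ in tier }t}\rho_a(\La_t)/R_a\]
is onto, with negligible kernel. Each factor is a quotient of $\rho_a(L_a)$ by a negligible normal subgroup. In particular, $\La_n$ is of type $F_\infty$.
\end{cor}
\begin{proof}
Each $L_a$ maps onto its own factor and trivially to the others. So the kernel is the product of the images of the normal subgroups $L_a\cap\rho_a^{-1}(R_a)$, which are negligible by Proposition~\ref{layers}(2). The factors are of type $F_\infty$ by Proposition~\ref{layers}(1).
\end{proof}

\section{Finite-index subgroups.}\label{descent}

Let $H\leq G$ have finite index, not necessarily normal. By Proposition~\ref{twists} and Corollary~\ref{quotients}, we already know that $\out H$ is of type $F_\infty$ if it is virtually generated by Dehn twists. To reach $G$, we compare the components of the two groups. Since $\cP(G)$ and $\cP(H)$ are identified, each component of $G$ is a union of finitely many components of $H$, of the same type and tier. When discussing $H$--trees, we omit intersections with $H$ from the notation.

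\subsection{Comparing JSJ trees.}

\begin{lem}\label{virtual}
Let $C\in\cP(G)$. Let $T$ be an $H$--tree whose edge groups lie in $G$--conjugates of $C$, and in which all $G$--conjugates of $C$ are elliptic. Then every vertex group $V$ of $S_C$ is elliptic in $T$.
\end{lem}
\begin{proof}
We can assume that $H$ is normal. Let $\mathcal I$ be the family of groups $V\cap gCg^{-1}$ with $g\in G$. If the lemma fails, then $V_1=V\cap H$ splits relative to $\mathcal I$ over a subgroup of a member of $\mathcal I$. Choose such a splitting so that the hull $C'$ of its edge group has minimal height. It extends to a splitting of $H$, by refining $S_C$ and collapsing the old edges.

Take a JSJ tree for $H$ over the subgroups of the $G$--conjugates of $C'$, relative to the $G$--conjugates of $C$. Then $V_1$ is not elliptic in it, and we let $T_1=\Min(V_1)$. The family of elliptic subgroups of $V_1$ is $V$--invariant. By our choice of $C'$, the hull of each edge group of $V_1\curvearrowright T_1$ is a conjugate of $C'$.

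Having the same hull is an admissible equivalence relation, since these hulls are elliptic. By (T3), the group $V$ acts minimally on the tree of cylinders $T_c$, relative to $\mathcal I$. Let $Y$ be a cylinder, with hull $C''$ and stabiliser $\Omega=V\cap N_G(C'')$. The group $\ov\Omega=\Omega/(\Omega\cap C'')$ is torsion-free. The image $\ov\Omega_1$ of $\Omega\cap H$ acts with trivial edge groups on the quotient of $Y$ by $V_1\cap C''$.

If $\ov\Omega_1$ is not elliptic, (T4) gives a nontrivial free splitting of $\ov\Omega$. The incident edge groups of $T_c$ and the intersections of $\Omega$ with the members of $\mathcal I$ are elliptic in it. We refine $T_c$ by this splitting and collapse the old edges. This contradicts \eqref{rigid}.

If $\ov\Omega_1$ is elliptic, then $\Omega\cap H$ fixes a vertex $y_0\in Y$, and its other vertex stabilisers in $Y$ lie in $C''$. Since $T_1$ is minimal, some vertex $y\neq y_0$ of $Y$ lies in a second cylinder. The $V$--stabiliser of the edge of $T_c$ joining $y$ to $Y$ lies virtually in $C''$, and hence in $C''$. This edge again contradicts \eqref{rigid}.
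\end{proof}

\begin{lem}\label{same tree}
Let $b$ be a component of $H$ that is active or of surface type. Let $P$ denote $C$ if $b$ has free type, and $N$ otherwise. Then the $H$--tree $S_{P\cap H}$ can be obtained from the $G$--tree $S_P$ by collapsing the edges whose $H$--stabiliser is not $H$--conjugate into $P$.
\end{lem}
\begin{proof}
We first show that each $G$--conjugate $P^*$ of $P$ is elliptic in $S_{P\cap H}$. We add a star to the objects associated with $P^*$. They have the same supports as those associated with $P$. Suppose that $P^*$ is not elliptic.

For free type, $D^*$ fixes an edge by Lemma~\ref{commuting}(1). This is impossible, as $\Theta$ is disjoint from $\supp C$.

For surface type, $C^*$ cannot fix a unique vertex. So either $C^*$ or $D^*$ fixes an edge, and we can assume that it lies in $N$. Comparing supports, we get $C^*\leq C$ in the first case, and $C\leq Z_G(D^*)=C^*$ in the second. Thus $N^*=N$, a contradiction.

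For linear type, $W^*$ cannot fix a unique vertex. So a subgroup $W_1\leq W^*$ of corank at most $1$ fixes an edge, and we can assume that $W_1\leq N$. Each element of $W_1$ commutes with a conjugate of itself in $W$, so $W_1\leq W$ by (A1). Since $W_1$ is centralised by $N^*\cap H\not\leq N$, it is a shadow of $N\cap H$. Thus $b$ has rank at most $1$, a contradiction.

By Lemma~\ref{virtual}, there is now an $H$--equivariant map $S_P\to S_{P\cap H}$. It sends to a point each edge whose stabiliser is not $H$--conjugate into $P$. So the collapse in the statement dominates $S_{P\cap H}$. It is also a $(P\cap H)$--tree for $H$.
\end{proof}

The collapse in Lemma~\ref{same tree} does not affect edges with stabiliser in $P$. This has two consequences. For free type, $G$ and $H$ have the same subtree $Y$, the same blank vertices and the same markers. For the other types, they have the same shadows, up to finite index.

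In the linear case, it follows that $G$ and $H$ have the same subgroup $W_0$, up to finite index. Indeed, a homomorphism $N\cap H\to\Z$ vanishing on shadows can be restricted to a finite-index normal subgroup of $N$, averaged over $N$, and rescaled so that it extends to $N$. On the centre, this only multiplies it by a nonzero constant.

Even without Lemma~\ref{same tree}, the collapse is a $(P\cap H)$--tree, so shadows for $H$ are always shadows for $G$. Hence ranks for $H$ are at least those for $G$. So, if one linear-type component of $H$ is active, then so is the component of $G$ containing it, and so are all the components of $H$ that the latter contains.

\begin{lem}\label{same surfaces}
Let $C\in\cP(G)$ be closed, and let $S_1\leq X_H:=\pi(N\cap H)$ be a surface for $H$. Then $S_1$ has finite index in its commensurator $S$ in $X$, which is a QH vertex group of a cyclic splitting of $X$. Either $S$ is a surface for $G$, or $\Mod(S)$ is finite.
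\end{lem}
\begin{proof}
We have just seen that the families $\cH$ for $G$ and $H$ agree up to finite index. Let $X_1\lhd X$ be the normal core of $X_H$. By (T4), the one-ended factors of $X$ relative to $\cH$ remain relatively one-ended in $X_1$. So we can assume that $X$, $X_H$ and $X_1$ are one-ended relative to $\cH$.

By (T2), $S_1\cap X_1$ lies in a flexible vertex group $S_2$ of a JSJ tree of $X_1$. By (T3), $X$ acts on the tree of cylinders of this tree, for the relation of commensurability. The group $S_2$ is a vertex stabiliser of the tree of cylinders, and its incident edge groups are boundary subgroups. The $X$--stabiliser $S$ of this vertex is a torsion-free finite extension of $S_2$ that permutes the boundary subgroups. So it is QH, by Nielsen realisation \cite{Ker83}. Collapsing the edges that are not incident to the orbit of this vertex gives the required cyclic splitting.

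The group $S\cap X_H$ is QH in $X_H$ and contains $S_1$, so it equals $S_1$ by (T2). If $\Mod(S)$ is infinite, then $S$ lies in a flexible vertex group of $X$, again by (T2). The same argument shows that this flexible group meets $X_H$ in $S_1$, so it equals $S$.
\end{proof}

\subsection{Comparing components.}

Let $\Phi\leq\aut G$ be the finite-index subgroup of automorphisms that represent elements of $\out^0G$, preserve $H$, and restrict to representatives of elements of $\out^0H$. The homomorphisms $\rho$ for both $G$ and $H$ are defined on $\Phi$.

\begin{prop}\label{comparison}
Let $a$ be a component of $G$ in tier $t$. Let $b_1,\dots,b_m$ be the components of $H$ that it contains, and suppose that one of them is active.
\begin{enumerate}
\item A finite-index subgroup of the preimage of $L_a$ in $\Phi$ restricts into $\La_{t-1}(H)\cdot L_{b_1}\cdots L_{b_m}$.
\item Each $\rho_{b_i}$ has finite image on $\Phi\cap\ker\rho_a$.
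\item If $\varphi\in\Phi$ and $\rho_{b_i}(\varphi)\in Q_{b_i}$ for all $i$, then $\rho_a(\varphi)\in Q_a$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with (1). For free type, Lemma~\ref{finite index}(1) shows that a finite-index subgroup restricts to automorphisms of $H$ that are inner on the vertex groups of $H\curvearrowright S_C$. Apply Lemma~\ref{retraction}(3) to this admissible $H$--tree. Intersecting each factor of the semidirect product with the preimage of $\out^0H$ yields a finite-index subgroup, and we obtain (1).

For the other types, let $N_i$ be the $G$--conjugate of $N$ corresponding to $b_i$. Cyclic splittings of $X$ restrict to cyclic splittings of its finite-index subgroups, so subgroups that are universally elliptic for $H$ are universally elliptic for $G$. By Lemma~\ref{finite index}(1), for all $\varphi$ in a finite-index subgroup, the restriction of $\varphi$ to $N_i\cap H$ agrees with that of some $\varphi_i\in L_{b_i}$. By Lemma~\ref{same tree}, $\varphi|_H$ differs from $\varphi_1\cdots\varphi_m$ by an automorphism that is inner on all vertex groups of $H\curvearrowright S_N$. The latter lies in $\wt\La_{t-1}(H)$, which contains $\La_{t-1}(H)$ with finite index.

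Part~(2) holds because the objects acted upon for $H$ are determined by those for $G$ up to finite ambiguity. For free type, $X_H$ has finite index in $X$, and the sets $\cM$ are quotients of the same set of markers by $B\cap H$ and $B$. For surface type we use Lemma~\ref{same surfaces}, and for linear type we use the comparison of the groups $W_0$.

Part~(3) only has content for free type. There, $\varphi$ acts on a finite-index subgroup of each member of $\cF$ as conjugation by an element of $X$. Since roots are unique, it does so on the whole member.
\end{proof}

\subsection{Conclusion.}

\begin{proof}[Proof of Theorem~\ref{B}]
We use the groups $\La_t=\La_t(G)$ from Section~\ref{components}. Part~(2) is Corollary~\ref{quotients}, so we only need to prove that $\out G/\La_n$ is negligible.

Let $H\leq G$ be as in Theorem~\ref{Fio}. By Proposition~\ref{twists}, $\La_n(H)$ has finite index in $\out H$. Let $\Phi_t\lhd\Phi$ consist of the automorphisms that restrict into $\La_t(H)$. Then $\Phi_n$ has finite index in $\aut G$. The group $\Phi_0$ consists of inner automorphisms, since roots are unique. Let $\Psi\lhd\Phi$ be the preimage of $\La_n(G)$. It suffices to show that $\Phi_t$ is negligible modulo $(\Phi_t\cap\Psi)\Phi_{t-1}$, for every $t$.

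Consider the homomorphism $\ov\rho$ given by Corollary~\ref{quotients} for $H$. Its kernel on $\Phi_t/\Phi_{t-1}$ is negligible. So we need to show that $\ov\rho(\Phi_t)/\ov\rho(\Phi_t\cap\Psi)$ is negligible.

Let $\Phi'\lhd\Phi_t$ consist of the $\varphi$ such that $\rho_b(\varphi)\in Q_b$ for all components $b$ of $H$ in tier $t$. The quotient $\Phi_t/\Phi'$ is negligible, because $\rho_b(\La_t(H))\leq R_b\cdot Q_b$.

Let $a$ be a component of $G$ in tier $t$ that contains an active component of $H$. Let $\Psi_a\leq\Phi_t\cap\Psi$ be the subgroup provided by Proposition~\ref{comparison}(1). The homomorphism $\ov\rho$ maps it trivially to the factors indexed by the components of $H$ outside $a$. By Propositions~\ref{layers}(1) and~\ref{comparison}(3), the group $\rho_a(\Psi_a)$ contains a finite-index subgroup of $\rho_a(\Phi')$. So, by Proposition~\ref{comparison}(2), finitely many cosets of $\ov\rho(\Psi_a)$ cover the projection of $\ov\rho(\Phi')$ to the factors indexed by the components inside $a$.

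This holds for every such $a$, and the remaining factors are trivial. Hence $\ov\rho(\Phi')$ is finite modulo $\ov\rho(\Phi_t\cap\Psi)$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The group $\La_n$ is of type $F_\infty$ by Corollary~\ref{quotients}, and $\out G/\La_n$ is virtually polycyclic by Theorem~\ref{B}. So $\out G$ is of type $F_\infty$. The group of inner automorphisms is the quotient of $G$ by its finitely generated abelian centre, so it is of type $F_\infty$ too. Hence so is $\aut G$.
\end{proof}

\end{document}
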